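# An open image theorem for postcritically finite rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a postcritically finite rational map over a number field, not conjugate to a power, Chebyshev or Lattès map. If $f$ is quadratic, or more generally has monodromy group of prime-power order, we prove that the arboreal Galois group of $(f,a)$ has finite index in the arithmetic iterated monodromy group for every base point $a$ outside finitely many forward orbits. An infinite exceptional orbit can occur. For $f$ of any degree and monodromy, we show that the constant field is cyclotomic up to a finite extension, and that the geometric iterated monodromy group is weakly regular branch with all proper quotients virtually nilpotent.

## 1. Introduction

Let $k$ be a number field. Let $f\in k(x)$ be postcritically finite (PCF), of degree $d\ge2$, with postcritical set $P$. For $t$ transcendental, let $T=\bigsqcup_{n\ge0}f^{-n}(t)$ be the tree of preimages, and put
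$$\Omega=k(T),\qquad k_\infty=\Omega\cap\bar k,\qquad G=\mathrm{Gal}(\Omega/k(t)),\qquad \Gamma=\mathrm{Gal}(\Omega\bar k/\bar k(t)).$$
Thus $G$ and $\Gamma$ are the arithmetic and geometric iterated monodromy groups, and $C=G/\Gamma=\mathrm{Gal}(k_\infty/k)$. For $a\in\mathbb P^1(k)\setminus P$, the arboreal Galois group
$$D_a=\mathrm{Gal}\Big(\bigcup_n k(f^{-n}(a))\,/\,k\Big)$$
is a decomposition subgroup of $G$.

We call $f$ *exceptional* if it is conjugate to $x^{\pm d}$, to $\pm$ a Chebyshev polynomial, or to a Lattès map. Exceptional maps are governed by the arithmetic of $\mathbb G_m$ and of elliptic curves. **Throughout, $f$ is PCF and not exceptional.**

In their study of $1/(x-1)^2$, Ejder, Kara and Ozman [EKO] list three basic problems: describe $\Gamma$, determine $k_\infty$, and decide when $[G:D_a]<\infty$. The last is the analogue of Serre's open image theorem.

### Previous results

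*Specializations.* Criteria for $D_a=G$ are known for $x^2-1$ [ABCCF] and for $1/(x-1)^2$ [EKO]. The best general result is due to Benedetto, Ghioca, Juul and Tucker [BGJT]: if the monodromy group of $f$ is an $\ell$-group, then $D_a=G$ for $a$ outside a thin set. This leaves the index undetermined on a set whose counting function grows like a power of the height.

*Constants.* For polynomials, $k_\infty\subset k(\mu_{d^\infty})$ is classical. Pink [Pi] and Adams–Hyde [AH] determine $k_\infty$ for quadratic and unicritical polynomials. For other rational maps, $k_\infty$ has been studied for special critical portraits [EKO, E]. Fariña-Asategui [F] proved that $k_\infty/k$ is finite when $\Gamma$ is branch, and Peng [Pe, Conjecture 3] conjectured the converse.

*Structure.* Branching properties of $\Gamma$ are known for particular families [Pi, AH, HLW], including quadratic maps with no periodic critical point [Pe].

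### New results

**Theorem A (open image).** *Suppose that the Galois group of $f(x)-t$ over $\bar k(t)$ is an $\ell$-group for some prime $\ell$; for example, suppose $d=2$. Then*
$$\mathcal E=\{a\in\mathbb P^1(k):\ a\in P\ \text{ or }\ [G:D_a]=\infty\}$$
*is a union of finitely many forward orbits of $f$.*

In particular, $\mathcal E$ has $O(\log\log B)$ points of multiplicative height at most $B$, and $D_a$ is open for all but finitely many $a\notin f(\mathbb P^1(k))$.

The next two theorems need no hypothesis on the degree or the monodromy. Let $\Lambda$ be the set of primes $\ell$ such that some open subgroup of $\Gamma$ surjects onto $\mathbb Z_\ell$. All such primes are at most $d$.

**Theorem B (constant field).** *There is a finite extension $k'/k$ such that*
$$k'k_\infty=k'(\mu_{\ell^\infty}:\ell\in\Lambda).$$

**Theorem C (structure).**

1. *The quotient of $\Gamma$ by any nontrivial closed normal subgroup is virtually nilpotent.*
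2. *$\Gamma$ is weakly regular branch: it has a closed normal subgroup $K\neq1$ containing $K\times\dots\times K$, acting on the $d$ subtrees at level one. In particular $\Gamma$ has positive Hausdorff dimension.*
3. *If $f$ has no periodic critical point, then $\Lambda=\emptyset$. Whenever $\Lambda=\emptyset$, the group $\Gamma$ is just infinite and regular branch.*

Together with [F], these show that $k_\infty/k$ is finite if and only if $\Gamma$ is branch. This proves Peng's conjecture, the exceptional maps being treated in [Pe].

The orbits in Theorem A cannot be replaced by a finite set.

**Example.** Take $f=1/(x-1)^2$ over $\mathbb Q$. Let $\alpha\in T$ have children $\alpha_1,\alpha_2$, and let $\alpha_{i1}$ be a child of $\alpha_i$. As observed in [EKO, §4],
$$\alpha=(\alpha_1-1)^{-2},\qquad \alpha_1-1=-(\alpha_2-1),\qquad \alpha-1=\big((\alpha_1-1)(\alpha_{11}-1)(\alpha_{21}-1)\big)^{-2}.$$
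So the elements $\alpha-1$ generate a 2-divisible group containing $t$ and $-1$. Hence $\Omega\supset\mathbb Q(\mu_{2^\infty},t^{1/2^\infty})$. This field has a two-dimensional Galois group over $\mathbb Q(t)$, in which the decomposition group at $t=-1$ is one-dimensional. Thus $-1\in\mathcal E$.

The orbit $-1\mapsto\frac14\mapsto\frac{16}9\mapsto\cdots$ is infinite, because $v_3(x)<0$ implies $v_3(f^3(x))=4v_3(x)$. A rational function that fixes $-1$ and commutes with an iterate of $f$ fixes infinitely many points, so it is the identity. Therefore [BGJT, Question 1.1], which asks whether such base points always give finite index, has a negative answer.

Theorem A relies on Faltings' theorem and is ineffective: we do not identify the finitely many orbits.

### Sources of the methods

Passing to a limit of decomposition groups and applying Faltings' theorem follows Cadoret and Tamagawa [CT]. They treat $\ell$-adic Lie groups, and Theorem C takes the place of Lie theory here. The orbifold argument in §4 is modelled on Pakovich [Pa], and the use of locally normal subgroups on [CRW]. The subgroup $\Gamma^0$ below is the mixing subgroup that Radi [R] constructs under an additional transitivity hypothesis. Step 1 of §7 adapts Zheng's double commutator lemma for invariant random subgroups [Z]. Step 4 uses the Manin–Demjanenko height argument, as in [BMZ].

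## 2. Notation

All subgroups, including commutator subgroups $A'$ and lower central terms $\gamma_j(A)$, are closed. Write $T_n=f^{-n}(t)$ and let $\partial T$ be the space of ends. An end $\xi$ passes through vertices $\xi_n\in T_n$, and $\partial_v$ is the set of ends through $v$.

The group $\Gamma$ is topologically finitely generated and acts faithfully and transitively on $\partial T$. The order of $G$ involves only primes $\le d$. We write $G_v,\Gamma_v,\Gamma_\xi$ for stabilizers and $\mathrm{St}(n)\le\Gamma$ for the pointwise stabilizer of $T_n$.

**Restriction.** For each $v\in T_1$, choose a $\bar k$-isomorphism, sending $t$ to $v$, from $\Omega\bar k$ onto the field generated by the iterated preimages of $v$. Composing these identifies $T$ with the subtree at any vertex $v$, by $w\mapsto vw$. We get surjections $\theta_v:G_v\to G$ and $\theta_v:\Gamma_v\to\Gamma$, compatible with the maps to $C$. Their kernel $E_v\le\Gamma$ is the pointwise stabilizer of $\partial_v$. For $A\le G$ put
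$$A|_v=\theta_v(A\cap G_v).$$
For $g\in\Gamma$, the maps $\theta_v$ and $h\mapsto\theta_{gv}(ghg^{-1})$ differ by conjugation by an element of $\Gamma$. So if $N\lhd\Gamma$, then $\Psi(N):=N|_v$ is normal and independent of $v\in T_1$. Moreover $N|_v=\Psi^n(N)$ for $v\in T_n$.

The *rigid stabilizer* $R_v$ consists of the elements of $\Gamma$ acting trivially outside $\partial_v$. It commutes with $E_v$, and lies in $\mathrm{St}(n)$ if $v\in T_n$. We use the standard double commutator lemma:
$$\text{if $S\le R_v$ normalizes $A$ and some $a\in A$ moves $v$, then } S'\le A.\tag{2.1}$$
Indeed, for $s,s_1\in S$, the commutator of $sas^{-1}a^{-1}\in A$ with $s_1$ is $[s,s_1]$.

**Inertia.** Fix a compatible system of roots of unity. Each place of $\Omega\bar k$ above $t=x$ then has a canonical inertia generator. Its order $\nu(x)\le\infty$ is $1$ for $x\notin P$. It is infinite exactly when $x$ lies in the set $P^*$ of points on periodic cycles containing a critical point. Write $e_f$ for the local degree. A PCF map is exceptional if and only if $\nu(f(x))=e_f(x)\nu(x)$ for all $x$, and its group is then virtually abelian [DH, §9].

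A *cusp* is a place above $P$. We use the same letter $\sigma$ for a cusp and its generator, so the cusp $g\cdot\sigma$ has generator $g\sigma g^{-1}$. The powers $\sigma^m$, $m\ge1$, are *inertia elements*. Let $\mathcal I_p$ be the compact homogeneous $\Gamma$-space of cusps above $p$, with its invariant probability measure, and let $\mathcal I=\bigsqcup_{p\in P}\mathcal I_p$.

A vertex $v\in T_n$ has a value $v(\sigma)\in f^{-n}(p)$ at $\sigma\in\mathcal I_p$. The vertices with a given value $x$ form one $\sigma$-cycle, of length $e=e_{f^n}(x)$. For these vertices,
$$\theta_v(\sigma^e)\ \text{ is the canonical generator at a place above } x.\tag{2.2}$$

**Genus.** For $A\le\Gamma$, let $\lambda_A(\sigma)\le\infty$ be the least $m\ge1$ with $\sigma^m\in A$. Write $\lambda_v$ and $\lambda_\xi$ when $A=\Gamma_v$ or $\Gamma_\xi$. If $A$ is open and its curve has genus $g$, Riemann–Hurwitz reads
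$$\int_{\mathcal I}1/\lambda_A=|P|-2+\frac{2-2g}{[\Gamma:A]}.$$
Say that $A$ has *low genus* if every open subgroup containing it has genus at most $1$. For example, $\Gamma_\xi$ has low genus. By monotone convergence,
$$\int_{\mathcal I}1/\lambda_A=|P|-2\qquad\text{if $A$ has low genus and infinite index.}\tag{2.3}$$

## 3. Inertia separates ends

Let $Z(\sigma)$ be the set of ends $\xi$ with $\xi_n(\sigma)\in P$ for all $n$. The values $\xi_n(\sigma)$ then run backwards around a periodic cycle. If $\xi\notin Z(\sigma)$, then by (2.2) the function $\lambda_\xi$ is finite and constant near $\sigma$, and $\sigma^{\lambda_\xi(\sigma)}$ acts trivially near $\xi$.

**Lemma 3.1.** *If $\lambda_\xi=\lambda_\eta$ almost everywhere on $\mathcal I$, then $\xi=\eta$.*

*Proof.* Call $x\in\mathbb P^1$ *flat* if an inertia generator above $x$ has almost everywhere constant orbit length on $\partial T$. That length is then $\nu(x)$. By (2.2), if $f(x)$ is flat, then so is $x$, and $\nu(f(x))=e_f(x)\nu(x)$. Points outside $P$ are flat. Since $f$ is not exceptional, some periodic $p\in P$ is not flat. Replacing $f$ by an iterate, assume $f(p)=p$, and put $e=e_f(p)$. Choose $\sigma\in\mathcal I_p$ with $\xi\in Z(\sigma)$.

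*Case $e=1$.* Here $Z(\sigma)=\{\xi\}$. If $\eta\ne\xi$, then $\lambda_\eta$ is constant near $\sigma$. Hence $\lambda_{g\xi}(\sigma)=\lambda_\xi(g^{-1}\cdot\sigma)$ is constant for almost all $g$ near $1$. So $\sigma$ has almost everywhere constant orbit length on some $\partial_{\xi_n}$. By (2.2), $p$ is flat, a contradiction.

*Case $e\ge2$.* Now $\lambda_\xi$ and $\lambda_\eta$ are continuous maps $\mathcal I_p\to\mathbb N\cup\{\infty\}$, so they agree on all of $\mathcal I_p$. Write $\xi\sim\eta$ for this $\Gamma$-invariant equivalence relation. We first show that its classes are finite.

The *depth* of an iterated preimage $x$ of $p$ is the least $j$ with $f^j(x)=p$. Since $p$ is not flat, $f^{-1}(p)\ne\{p\}$, so all depths occur. Before reaching $p$, an orbit visits each critical point at most once. So there is an integer $c\ge1$ with
$$e^{n-j}\le e_{f^n}(x)\le e^{n-j+c}\qquad\text{for all $x\in f^{-n}(p)$ of depth $j$.}\tag{3.1}$$
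Enlarge $c$ so that every iterated preimage of $p$ in $P$ has depth at most $c$.

For $n\ge8c$, declare $v,w\in T_n$ equivalent if $\min(\lambda_v,e^{n-c})=\min(\lambda_w,e^{n-c})$ on $\mathcal I_p$. At each cusp of $\mathcal I_p$, either $\xi_n$ has value outside $P$ and $\lambda_{\xi_n}=\lambda_\xi$, or else $\lambda_{\xi_n}\ge e^{n-c}$. So $\xi\sim\eta$ implies that $\xi_n$ and $\eta_n$ are equivalent.

By Lüroth's theorem, this block system on $T_n$ comes from a factorization $f^n=A\circ B$, where $\deg B$ is the block size. The function $\min(e_{f^n},e^{n-c})$ on $f^{-n}(p)$ is constant on the fibres of $B$. By (3.1), points of depths $3c$, $5c$ and $7c$ lie in three distinct fibres, all contained in $f^{-8c}(p)$. By Riemann–Hurwitz, three fibres contain at least $\deg B+2$ points. Thus $\deg B\le d^{8c}$, and the $\sim$-classes are finite.

The class of $\xi$ lies in $Z(\sigma)=\{\zeta:\lambda_\zeta(\sigma)=\infty\}$. Via $\sigma$, this set is a principal homogeneous space for the torsion-free group $\varprojlim\mathbb Z/e^n$. A finite block in such a space is a point. ∎

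**Corollary 3.2.**

(a) *If $\xi\ne\eta$, some inertia element acts trivially near $\xi$ and moves $\eta$.*

(b) *$\Gamma$ is not virtually abelian.*

(c) *If $A\le\Gamma_\xi$ has low genus and $A\le B\le\Gamma$, then either $B$ is open or $B\le\Gamma_\xi$.*

*Proof.* (a) The cusps with $\xi\in Z(\sigma)$ and $\lambda_\xi(\sigma)<\infty$ form a null set, because $\{\sigma:\xi_n(\sigma)=x\}$ has measure $e_{f^n}(x)/d^n$. So if (a) fails, $\lambda_\eta\le\lambda_\xi$ almost everywhere. By (2.3) equality holds almost everywhere, contradicting Lemma 3.1.

(b) If $A$ is open, normal and abelian, then $\Gamma_\xi$ acts on the open set $A\xi$ through a finite group. All elements trivial near $\xi$ are then trivial on one fixed neighbourhood of $\xi$. This contradicts (a).

(c) Suppose $B$ has infinite index. We have $\lambda_B\le\lambda_A$ and $\lambda_\xi\le\lambda_A$, so by (2.3) all three agree almost everywhere. Since $\lambda_B$ is $B$-invariant, $\lambda_{b\xi}=\lambda_\xi$ almost everywhere for $b\in B$. Apply Lemma 3.1. ∎

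## 4. The structure of $\Gamma$

For $U$ open and normal in $\Gamma$, the index of $\Psi^n(U)$ is nonincreasing in $n$. Call $U$ *stable* if this index is constant. So $\Psi^n(U)$ is stable for large $n$.

**Lemma 4.1.** *A stable $U$ contains every $E_v$ and is transitive on $\partial T$. Every $U\cap\Gamma_v$ has genus $0$.*

*Proof.* The first two claims express equality in
$$[\Gamma:U|_v]=[\Gamma_v:(U\cap\Gamma_v)E_v]\le[\Gamma_v:U\cap\Gamma_v]\le[\Gamma:U].$$
Fix $\xi$ and let $Y_n$ be the curve of $U\cap\Gamma_{\xi_n}=\theta_{\xi_n}^{-1}(\Psi^nU)$. It covers the $\xi_n$-line with degree $[\Gamma:U]$, unramified outside $P$, so its genus is bounded. Since $Y_{n+1}\to Y_n$ has degree $d$, all the genera are at most $1$.

If $Y_n$ had genus $1$, every $Y_m\to Y_n$ would be unramified, hence abelian. Then $\Psi^n(U)$ would be abelian, contrary to Corollary 3.2(b). ∎

Call a subgroup of $\Gamma$ *locally normal* if its normalizer is open.

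**Proposition 4.2.** *Let $N$ be locally normal and $\xi\in\partial T$. Either $N|_{\xi_n}=1$ for all large $n$, or $N|_{\xi_n}$ is open for all large $n$. The second alternative holds if $N$ is a nontrivial normal subgroup of a stable group, such as $\Gamma$.*

*Proof.* Both properties persist as $n$ increases, so we may freely restrict to the subtree at any $\xi_m$.

First let $1\ne N\lhd U$ with $U$ stable. Since $U$ is transitive, $N$ moves $\xi$. By Lemma 4.1 and Corollary 3.2(c), $N(U\cap\Gamma_\xi)$ is open, so the orbit $N\xi$ is open. After restricting, we may assume $N$ is transitive on $\partial T$.

Suppose that no $N|_{\xi_n}$ is open, and fix $n$. The group $M=NE_{\xi_n}$ is normal in $U=N(U\cap\Gamma_{\xi_n})$, and $U/M\cong U|_{\xi_n}/N|_{\xi_n}$ is infinite. With $Y_j$ as in Lemma 4.1, $M$ defines an infinite Galois cover of $Y_0$, whose pullback to each $Y_j$ is connected. For $j\le n$ we have $E_{\xi_j}\le M$. So this pullback is branched only above $\xi_j\in P$, hence at no more than $b=|P|[\Gamma:U]$ points.

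Let $m_y\le\infty$ be its ramification order at $y\in Y_j$, and put
$$\chi_j=2-\sum_{y\in Y_j}(1-1/m_y).$$
Spherical orbifold groups are finite, so $2-b\le\chi_j\le0$. If $y'\in Y_{j+1}$ lies over $y$ with index $e$, then $m_y$ divides $em_{y'}$. Riemann–Hurwitz gives $\chi_{j+1}\le d\chi_j$, with equality only if $m_y=em_{y'}$ at every $y'$.

A negative orbifold characteristic is at most $-1/42$. Hence $\chi_j=0$ for $j\le n-c$, with $c$ independent of $n$. So $Y_{n-c}\to Y_0$ is a covering of Euclidean orbifolds. Its monodromy group, the image of $U$ on $T_{n-c}$, therefore has an abelian subgroup of index at most $6$. As $n$ is arbitrary and $U$ is finitely generated, $U$ is virtually abelian. This contradicts Corollary 3.2(b).

In general, after restricting we may assume that $N$ is normalized by a stable $U$. If $N\cap U\ne1$, apply the case just proved. Otherwise $N$ is finite. Since $U$ is transitive, all $N$-orbits on $\partial T$ have the same size $r$. Once $|N\xi_n|=r$, we have $N|_{\xi_n}=1$. ∎

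By Proposition 4.2 and Corollary 3.2(b), any two nontrivial normal subgroups of $\Gamma$ have nontrivial commutator.

**Proposition 4.3.** *There is an open normal subgroup $\Gamma^0=\Psi(\Gamma^0)$ such that every nontrivial $N\lhd\Gamma$ satisfies $\Psi^n(N)\supset\Gamma^0$ for large $n$.*

*Proof.* Consider the open normal subgroups that are periodic under $\Psi$. They are stable. Since they contain every $E_v$, they are closed under finite intersection. Let $\Gamma^0$ be the intersection of all of them.

By Lemma 4.1, the quotient of $\Gamma$ by each of them is a finite subgroup of $\mathrm{PGL}_2$, so it has an abelian subgroup of index at most $60$. Thus $\Gamma/\Gamma^0$ is virtually abelian, and $\Gamma^0\ne1$. As $\Psi$ permutes the periodic subgroups, $\Psi(\Gamma^0)\le\Gamma^0$. By Proposition 4.2, $\Gamma^0$ is open, and comparing indices gives $\Psi(\Gamma^0)=\Gamma^0$.

Finally, $\Psi^n(N)$ is eventually open of bounded index, hence eventually periodic. ∎

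**Proof of Theorem C(1).** Let $1\ne N\lhd\Gamma$, and choose $n$ with $\Psi^n(N)$ open. Then for each $v\in T_n$, the image of $E_v\cap\mathrm{St}(n)$ in $\Gamma/N$ is open. These $d^n$ groups are normal in $\mathrm{St}(n)$ and have trivial intersection, so their iterated commutator is trivial. Hence the intersection of their images is an open nilpotent subgroup of $\Gamma/N$. ∎

**Proof of Theorem C(2).** We first show that every $R_v$ is infinite.

For $N$ locally normal, let $\operatorname{supp}N$ be the set of ends where the second alternative of Proposition 4.2 holds. It is clopen, and an open subgroup of $N$ acts trivially outside it. Moreover
$$\operatorname{supp}(N_1\cap N_2)=\operatorname{supp}N_1\cap\operatorname{supp}N_2 .$$
To see this, intersect $N_1,N_2$ with an open subgroup normalizing both. Then $[N_1,N_2]\le N_1\cap N_2$, and two open subgroups of $\Gamma$ never commute.

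Call two ends equivalent if they lie in the same supports. By Corollary 3.2(c), the classes are either points or open. Suppose some $\partial_u$ lies in one class. For any $w$, the support of $E_{uw}$ misses $\partial_{uw}$, hence misses $\partial_u$. So $E_w=E_{uw}|_u$ is finite. By Corollary 3.2(a), some $E_w$ is nontrivial. By Dicman's lemma, its finitely many conjugates generate a finite normal subgroup. This contradicts Proposition 4.2, so the classes are points.

For any support $S$, the clopen sets $\{g:g\xi\in S\}$ and $\{g:g\eta\in S\}$ have equal measure, so neither properly contains the other. Hence for $\xi\ne\eta$ some support contains $\xi$ but not $\eta$. By compactness, each $\partial_v$ contains a nonempty support. So $R_v$ is infinite.

Now put $\Phi(N)=(N\cap R_v)|_v$ for $N\lhd\Gamma$ and $v\in T_1$. Then $R_v|_v=\Phi^n(\Gamma)$ for $v\in T_n$. By Proposition 4.3, choose $r\ge1$ with $\Psi^{r-1}\Phi(\Gamma^0)\supset\Gamma^0$, and set
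$$M=\bigcap_{0\le j<r}\Psi^j\Phi(\Gamma^0)\ne1.$$
Let $v\in T_n$ have ancestors $v_0,\dots,v_n=v$. For $0\le i<r$, let $A_i\lhd\Gamma_v$ consist of the elements acting trivially on $\partial_{v_j}\setminus\partial_{v_{j+1}}$ for all $j\equiv i\pmod r$ with $j<n$. Then $A_i|_v$ is obtained from $\Gamma$ by applying $\Phi$ at the steps $j\equiv i$ and $\Psi$ at the others. By the choice of $r$, it contains $M$.

The iterated commutator of the $A_i$ lies in $\bigcap_iA_i=R_v$. So $\Phi^n(\Gamma)\supset\gamma_r(M)\ne1$ for every $n$. Thus $L=\bigcap_n\Phi^n(\Gamma)$ is nontrivial, and $\Phi(L)=L$.

Take $K=L'$. Let $K_v\le R_v'$ be the copy of $K$ at $v$, and put $K^{(n)}=\prod_{v\in T_n}K_v$. Then
$$K\supset K^{(1)}\supset K^{(2)}\supset\cdots .$$
If $K\not\le\mathrm{St}(m)$, then $[\Gamma:\mathrm{St}(m+n)]\ge2^{d^n}$, so the Hausdorff dimension is positive. ∎

By construction, $G$ normalizes each $K^{(n)}$. By (2.1), **every nontrivial normal subgroup of $\Gamma$ contains some $K^{(n)}$.**

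## 5. Virtual characters

Call a profinite group *analytic* if it has finite rank and its order involves finitely many primes. This class is closed under subgroups, quotients, extensions and automorphism groups. An analytic group has an open subgroup that is a product of $\ell$-adic analytic pro-$\ell$ groups. See [DDMS, Chapters 5 and 8]; the product decomposition follows from Tate's $\ell$-nilpotence criterion.

Fix a prime $\ell$ and write $\mathrm{Lie}$ for the Lie algebra of the pro-$\ell$ factor. By Theorem C(1) we may define
$$\mathfrak g_n=\mathrm{Lie}(\Gamma/K^{(n)}),\qquad \mathfrak g=\varprojlim\mathfrak g_n .$$
For $v\in T_n$, the maps $\theta_v:\mathfrak g_{m+n}\to\mathfrak g_m$ are jointly injective. In particular there is an embedding of $\Gamma$-modules
$$\mathfrak g_n\hookrightarrow\mathrm{Ind}_{\Gamma_v}^{\Gamma}\mathfrak g_0\qquad(v\in T_n),\tag{5.1}$$
where $\Gamma_v$ acts on $\mathfrak g_0$ through $\theta_v$. It also follows that $\mathfrak g$ is nilpotent. Every $g\in\Gamma$ has a logarithm in $\mathfrak g$, defined in each $\mathfrak g_n$ as $\frac1m\log g^m$ for sufficiently divisible $m$.

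Let $\mathcal A$ be the space of *virtual characters*: germs at $1$ of continuous homomorphisms from open subgroups of $\Gamma$ to $\mathbb Q_\ell$. Each of them kills a nontrivial normal subgroup, so $\mathcal A=\bigcup_n(\mathfrak g_n^{\rm ab})^*$. It is a semisimple $\Gamma$-module with open stabilizers. We write $\phi(g)$ for $\phi(\log g)$. Let $\mathcal A_v=\theta_v^*\mathcal A$ be the subspace vanishing on $E_v$.

Put $\mathcal I^*=\bigsqcup_{p\in P^*}\mathcal I_p$. The *residue function* of $\phi\in\mathcal A$ is the locally constant function $\sigma\mapsto\phi(\sigma)$ on $\mathcal I^*$.

**Lemma 5.1.** *Every nonzero submodule of $\mathcal A$ contains a nonzero character of $\Gamma^0\cap\Gamma_v$ for some $v$. Consequently:*

(a) *a virtual character is determined by its residue function;*

(b) *every virtual character is a $\mathbb Q_\ell$-linear combination of Kummer characters of functions in $\Omega\bar k$ with zeros and poles above $P$.*

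*Proof.* Let $V\subset\mathcal A$ be irreducible, with open kernel $U$. For $v$ deep enough, (5.1) shows that $V^*$ is a subquotient of $\mathrm{Ind}_{\Gamma_v}^\Gamma W$ for a composition factor $W$ of $\mathfrak g_0$. An open normal subgroup acts unipotently on $\mathfrak g_0$, so $W$ has finite image. By Frobenius reciprocity, $V^{E_v}\ne0$.

For deep $v$, Proposition 4.3 gives $\Gamma^0\cap\Gamma_v\le UE_v$. So $V$ has a nonzero vector fixed by $\Gamma^0\cap\Gamma_v$. By transfer, it extends to a character of that group.

By Lemma 4.1 this group has genus $0$. Its characters are therefore combinations of Kummer characters, and a nonzero character is nonzero on some inertia group. Applying this to the submodule with zero residue function gives (a). By semisimplicity these characters span $\mathcal A$, which gives (b). ∎

**Proof of Theorem C(3).** We have $\ell\in\Lambda$ if and only if $\mathcal A\ne0$, if and only if $\mathfrak g\ne0$. If $P^*=\emptyset$, then $\Lambda=\emptyset$ by Lemma 5.1(a). If $\Lambda=\emptyset$, every $K^{(n)}$ is open. ∎

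**Normalization.** The fixed field of $\Gamma^0$ is a rational field $\bar k(y)$. Fix $v\in T_1$ and let $y_v$ be the copy of $y$ at $v$. Since $\theta_v^{-1}(\Gamma^0)=\Gamma^0\cap\Gamma_v$, we have $y=\tilde f(y_v)$ for a rational function $\tilde f$ of degree $d$.

Iterating along $v,vv,\dots$ and using the transitivity of $\Gamma^0$, we see that over a finite extension of $k$ the iterated $\tilde f$-preimages of $y$ generate $\Omega$. They form a tree $\Gamma^0$-isomorphic to $T$. So $\tilde f$ is PCF and non-exceptional, with geometric group $\Gamma^0$. Passing to $\tilde f$ does not change $\Lambda$, $\mathcal A$ or the groups $E_w$.

After passing to an iterate of $\tilde f$ and extending $k$, we obtain a *normalized* map, meaning:

- $\Gamma^0=\Gamma$, that is, every open subgroup $U$ satisfies $U|_v=\Gamma$ for all deep $v$;
- $P\subset\mathbb P^1(k)$, and each $p\in P^*$ is fixed, of local degree $e_p\ge2$.

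For a normalized map, $\sigma\in\mathcal I_p\subset\mathcal I^*$ and $v\in T_n$, formula (2.2) gives
$$\theta_v\log\sigma=\begin{cases}e_p^{-n}\log\sigma_v&\text{if }v(\sigma)=p,\\0&\text{otherwise.}\end{cases}\tag{5.2}$$
Here $\sigma_v\in\mathcal I_p$ is the restricted cusp. Exactly $e_p^n$ vertices fall under the first case.

The next lemma is needed only at the end of §7.

**Lemma 5.2.** *Let $\xi\in\partial T$ and $\phi_1,\phi_2,\ldots\in\mathcal A$. Suppose that for each $n$ there is a finite-dimensional $\mathcal F_n\subset\mathcal A$ such that, for all large $i$:*

(i) *$\phi_i\in\mathcal A_{\xi_n}+\mathcal F_n$;*

(ii) *$\phi_i$ vanishes on every inertia element in $E_{\xi_n}$.*

*Then $\phi_i\in\mathcal A_{\xi_1}$ for all large $i$.*

*Proof.* The spaces $\mathcal A_{\xi_n}$ decrease with $n$, so we may assume $f$ is normalized. By semisimplicity, we may take $\mathcal F_n$ to be $\Gamma_{\xi_n}$-stable with $\mathcal F_n\cap\mathcal A_{\xi_n}=0$. Put
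$$\mathcal I(n)=\{\sigma\in\mathcal I^*:\xi_n(\sigma)\in P^*\}.$$
If $\sigma\notin\mathcal I(n)$, some power of $\sigma$ lies in $E_{\xi_n}$. So by (ii), the residue function of $\phi_i$ is supported on $\mathcal I(n)$ for large $i$.

No nonzero residue function is supported on $\bigcap_n\mathcal I(n)$. Indeed, $\mathcal I(n)\cap\mathcal I_p$ has measure $(e_p/d)^n$, so such a function is supported above points with $e_p=d$. There is at most one such point $p$, because $f$ is not exceptional. By Lemma 5.1, a nonzero submodule supported on $\mathcal I_p$ would contain a nonzero character of some $\Gamma_v$ ramified at only one point of the $v$-line. No such character exists.

Choose an open normal $U$ acting trivially on $\mathcal F_1$, and $m\ge1$ with $U|_{\xi_m}=\Gamma$. By the previous paragraph, choose $n\ge m$ such that no nonzero element of $\mathcal F_m$ is supported on $\mathcal I(n)$. Let $i$ be large.

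The group $E_{\xi_m}$ acts trivially on $\mathcal A_{\xi_m}$ and preserves $\mathcal I(n)$. So for $g\in E_{\xi_m}$, the element $g\phi_i-\phi_i$ lies in $\mathcal F_m$ and is supported on $\mathcal I(n)$. It is therefore zero. Hence the class of $\phi_i$ modulo $\mathcal A_{\xi_1}$ is fixed by $(U\cap\Gamma_{\xi_m})E_{\xi_m}=\Gamma_{\xi_m}$. Thus the average $\bar\phi$ of $\phi_i$ over $\Gamma_{\xi_n}$ satisfies $\bar\phi\equiv\phi_i\pmod{\mathcal A_{\xi_1}}$.

The group $\Gamma_{\xi_n}$ is transitive on $\mathcal I(n)\cap\mathcal I_p$, so $\bar\phi$ has a constant residue $c_p$ there. Then $\psi=\sum_{g\in\Gamma/\Gamma_{\xi_n}}g\bar\phi$ has residue $e_p^nc_p$ on all of $\mathcal I_p$. By (5.2), $\theta_{\xi_n}^*\psi$ and $\bar\phi$ have the same residue function. So $\bar\phi\in\mathcal A_{\xi_n}\subset\mathcal A_{\xi_1}$. ∎

## 6. Proof of Theorem B

We may assume $f$ is normalized.

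**Lemma 6.1.** *If $g\in G$ fixes $T_1$ pointwise and $\theta_v(g)\in gK$ for all $v\in T_1$, then $g\in K$.*

*Proof.* Suppose $h\in gK$ fixes $T_n$ pointwise. Multiplying $g$ by an element of $K^{(1)}$, we can make all its first-level restrictions equal to $h$. The result lies in $gK$ and fixes $T_{n+1}$ pointwise. By induction and closedness, $1\in gK$. ∎

**The groups $G/K^{(n)}$ are analytic.** Let $Q\le G$ consist of the elements that fix $T_1$ pointwise and centralize $\Gamma/K^{(1)}$. Then $G/Q$ is analytic. For $g\in Q$, both $g$ and $\theta_v(g)$ centralize $\Gamma/K$, and they have the same image in $C$. So $g\mapsto(\theta_v(g)g^{-1})_{v\in T_1}$ is a homomorphism from $Q$ to the centre of $(\Gamma/K)^d$. Its kernel lies in $K$ by Lemma 6.1. Hence $G/K$ is analytic, and so are $C$ and all $G/K^{(n)}$.

Fix $\ell$. Put $\tilde{\mathfrak g}=\varprojlim\mathrm{Lie}(G/K^{(n)})$ and $\mathfrak c=\mathrm{Lie}(C)=\tilde{\mathfrak g}/\mathfrak g$. The maps $\theta_v$ extend to $\tilde{\mathfrak g}$ and induce the identity on $\mathfrak c$. Write $\gamma_j$ for the closed lower central series of $\mathfrak g$, and $V_j=\gamma_j/\gamma_{j+1}$. Each $V_j$ is a product of irreducible $\Gamma$-modules with finite image. By (5.1), $V_j^\Gamma$ is finite-dimensional.

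**Roots of unity.** By Lemma 5.1(a), $\mathfrak g_n^{\rm ab}$ is spanned by the images of the $\log\sigma$. Each image depends only on the restriction of the cusp $\sigma$ to a fixed finite extension of $\bar k(t)$. Galois acts on inertia generators through the cyclotomic character $\chi_\ell$. Hence an open subgroup of $\mathrm{Gal}(\Omega\bar k/k(t))$ acts on $\mathfrak g_n^{\rm ab}$ by the scalar $\chi_\ell$.

This action factors through $G$, and $\Gamma$ acts through a finite group. So after a finite extension of $k$, we have $\mu_{\ell^\infty}\subset k_\infty$ for all $\ell\in\Lambda$.

Let $\kappa:\mathfrak c\to\mathbb Q_\ell$ be the derivative of $\chi_\ell$ if $\ell\in\Lambda$, and $\kappa=0$ otherwise. Then $x\in\tilde{\mathfrak g}$ acts on $V_1$ by the scalar $\kappa(x)$. Since $C$ is analytic, it remains to prove that $\kappa$ is injective for every $\ell$. We need three facts.

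**(I) For each $n$, the maps $\theta_v$ ($v\in T_n$) are jointly injective on $V_j$.**

We may assume $\mathfrak g\ne0$. Choose $h\in\tilde{\mathfrak g}$ with $\kappa(h)=1$. It acts on $V_j$ by the scalar $j$, so its $j$-eigenspace in $\mathfrak g$ maps isomorphically onto $V_j$. The same holds for $\theta_vh$, and $\theta_v$ maps the first eigenspace into the second. So (I) follows from joint injectivity on $\mathfrak g$.

On $V_j^\Gamma$, all the $\theta_v$ with $v\in T_1$ induce the same endomorphism, which we call $\theta$.

**(II) On $V_1^\Gamma$ we have $\theta=1/d$. For $j\ge2$, neither $1$ nor $1/d$ is an eigenvalue of $\theta$ on $V_j^\Gamma$.**

Evaluation on $j$-fold brackets of the $\log\sigma$ embeds the continuous dual $V_j^*$ in the space of locally constant functions on $(\mathcal I^*)^j$. By (5.2), the operator $\mathcal T=\sum_{v\in T_1}\theta_v^*$ is given by
$$(\mathcal TF)(\sigma_1,\dots,\sigma_j)=\frac1{e_{p_1}\cdots e_{p_j}}\sum_vF\big((\sigma_1)_v,\dots,(\sigma_j)_v\big),\qquad\sigma_i\in\mathcal I_{p_i}.$$
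The sum is over the $v\in T_1$ with $v(\sigma_i)=p_i$ for all $i$, and there are at most $e_{p_1}$ of these.

For $j=1$, $\mathcal T$ is the identity on invariant functions. For $j\ge2$, the formula defines an operator on rational-valued locally constant functions, of norm at most $1/2$ for the real supremum norm. So $\mathcal T-1$ and $\mathcal T-d$ are injective, and they remain so after tensoring with $\mathbb Q_\ell$. On invariants, $\mathcal T$ is the transpose of $d\theta$. This proves (II).

**(III) For $j\ge2$, a continuous $\Gamma$-equivariant linear map $\delta:V_1\to V_j$ commuting with all $\theta_v$ is zero.**

By (II), $\delta$ kills $V_1^\Gamma$. Let $w\in V_1$ be fixed by an open subgroup $U$. For deep $v$, the vector $\theta_vw$ is fixed by $U|_v=\Gamma$, so $\theta_v\delta w=0$. By (I), $\delta w=0$. Such vectors $w$ are dense, so $\delta=0$.

**Injectivity of $\kappa$.** Let $c\in\ker\kappa$. We show by induction on $j$ that $c$ has a lift $x\in\tilde{\mathfrak g}$ with
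$$gx\equiv x,\qquad\theta_vx\equiv x\pmod{\gamma_j}\qquad(g\in\Gamma,\ v\in T_1).\tag{6.1}$$
Any lift works for $j=1$.

Suppose (6.1) holds for $j$. Differentiating gives $[x,\mathfrak g]\subset\gamma_j$. So $\operatorname{ad}x$ induces an equivariant map $V_1\to V_j$ commuting with the $\theta_v$. This map is zero: by $\kappa(c)=0$ if $j=1$, and by (III) if $j\ge2$.

Hence, modulo $\gamma_{j+1}$, the image of $x$ in each $\mathrm{Lie}(G/K^{(n)})$ has a finite $\Gamma$-orbit. Averaging changes $x$ by an element of $\gamma_j$ and makes it invariant modulo $\gamma_{j+1}$. The class of $\theta_vx-x$ then lies in $V_j^\Gamma$ and is independent of $v$. By (II), it equals $(\theta-1)z$ for some $z\in V_j^\Gamma$. Subtracting a lift of $z$ gives (6.1) for $j+1$.

Since $\mathfrak g$ is nilpotent, we reach a lift with $\theta_vx=x$ for all $v\in T_1$. For large $m$, an element $g\in G$ with image $\exp(\ell^mx)$ in $G/K^{(1)}$ satisfies the hypothesis of Lemma 6.1. So $g\in K$ and $c=0$. ∎

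## 7. Proof of Theorem A

### Arithmetic input

Besides Faltings' theorem, we use two known results. Let $X/k$ be a smooth projective geometrically connected curve and $B$ a reduced divisor on it. Let $S$ be a finite set of primes, and fix a smooth model of $X$ over the $S$-integers in which $B$ is étale.

**(DG)** [DG, D]. If $\deg B\ge5$, only finitely many $x\in X(k)\setminus B$ meet $B$ with multiplicity divisible by $\ell$ at every prime outside $S$.

**(SI)** (Abhyankar's lemma; [GM], [Be, Proposition 4.2]). Consider a Galois cover of $X$ that extends to an étale cover of the complement of $B$ in the model. Suppose $x\in X(k)\setminus B$ meets $y\in B$ with multiplicity $\mu>0$ at $\mathfrak q\notin S$. Then the inertia group at $\mathfrak q$ in the fibre over $x$ is conjugate to the group of $\mu$-th powers in an inertia group above $y$.

One set $S$ works in (SI) for our whole tower. Indeed, outside finitely many primes, $f$ is finite étale over the complement of the closure of $P$, and hence so is every $f^n$.

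### A limit of counterexamples

We have $f(\mathcal E)\subset\mathcal E$, since $D_a$ is a restriction $D_{f(a)}|_v$ when $f(a)\notin P$. Finite extensions of $k$ do not affect membership in $\mathcal E$. Also, a forward orbit meets $\mathbb P^1(k)$ in a forward orbit or not at all. So we may extend $k$. The group $\Gamma$ is pro-$\ell$, and by Theorem B we may assume that $G$ is a finitely generated pro-$\ell$ group with $k_\infty\subset k(\mu_{\ell^\infty})$.

By Northcott's theorem, a point with an infinite backward orbit in $\mathbb P^1(k)$ is periodic, and there are finitely many such points. So it suffices to show that $\mathcal E\setminus f(\mathcal E)$ is finite. Suppose it contains distinct points $a_1,a_2,\ldots\notin P$, and put $D_i=D_{a_i}$. Note that $D_i\Gamma=G$.

The closed subgroups of $G$ form a compact metrizable space. In it, $A_i\to A$ means that for each open normal $\mathcal U\le G$ we have $A_i\mathcal U=A\mathcal U$ for large $i$. Limits commute with continuous images and with intersection with open subgroups. Open subgroups of $G$ are isolated points, because their Frattini subgroups are open. The same holds in $\Gamma$.

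After passing to a subsequence, we may assume
$$D_i\to H,\qquad D_i\cap E_w\to J_w\quad\text{for every vertex }w.$$
Put $H^0=H\cap\Gamma$. The curve of each $H\mathcal U$ is geometrically connected and has a rational point above $a_i$ for large $i$. By Faltings' theorem, **$H^0$ has low genus.**

Call an end $\eta$ *good* if $R'_{\eta_n}\le H$ for some $n$, and *bad* otherwise.

### Step 1. There is at most one bad end. If $\xi$ is bad, then $H$ fixes $\xi$ and $\lambda_{H^0}=\lambda_\xi$ almost everywhere.

Let $\xi$ be bad. Then $H^0$ has infinite index in $\Gamma$. We claim that for almost every cusp $\sigma$, each power of $\sigma$ that lies in $H$ fixes $\xi$.

If not, there are an inertia element $s$ and a set $W\subset\Gamma$ of positive measure such that $s_g=gsg^{-1}$ lies in $H$ and moves $\xi$ for all $g\in W$.

For fixed $\eta\ne\xi$, the set $\{g:s_g\xi=\eta\}$ is null. To see this, take a vertex $u$ on $\eta$ but not on $\xi$. Then $s_{rg}\xi=rs_g\xi$ for $r\in R_u$. The orbit $R_u\eta$ is infinite by Proposition 4.2, so Fubini's theorem on the cosets $R_ug$ applies.

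Hence for some $n$ there are distinct $v',v''\in T_n$, both different from $v=\xi_n$, such that $s_gv=v'$ and $s_gv=v''$ each hold on a subset of $W$ of positive measure.

By Fubini again, there is $g\in W$ with $s_gv=v'$ such that $rg\in W$ for a set of $r\in R_v$ of positive measure. For these $r$,
$$s_{rg}s_g^{-1}=r\cdot s_gr^{-1}s_g^{-1}\in H\cap(R_v\times R_{v'}).$$
So $H\cap(R_v\times R_{v'})$ projects onto an open subgroup of $R_v$. The same holds for $v''$. Both projections contain $R_{\xi_m}$ for large $m$. Taking commutators gives $R'_{\xi_m}\le H$, contrary to the badness of $\xi$. This proves the claim.

Thus $\lambda_\xi\le\lambda_{H^0}$ almost everywhere, and (2.3) gives equality. By Lemma 3.1 the bad end is unique. So $H$ fixes it.

### Step 2. Let $\xi$ be bad and $s\in E_{\xi_n}$ an inertia element. For each open normal $\mathcal U\le G$, the group $D_i$ contains a $\mathcal U$-conjugate of $s$ for large $i$. In particular $s\in J_{\xi_n}$.

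Write $s=\sigma^m$, and shrink $\mathcal U$ so that it fixes $T_n$ pointwise. For $u\in\mathcal U\cap\Gamma$, the element $usu^{-1}$ fixes $\xi$. By Step 1 it lies in $H$ for almost all $u$, hence for all $u$ by closedness.

For $n'>n$, the value of $\xi_{n'}$ at the cusp $u\cdot\sigma$ is $(u^{-1}\xi_{n'})(\sigma)$. The vertices $u^{-1}\xi_{n'}$ lie in $\sigma$-cycles of length at most $m$, and their number tends to infinity with $n'$. Choose $n'$ so that at least five values occur.

Let $\mathcal U'\le\mathcal U$ be open and normal in $G$, fixing $T_{n'}$ pointwise. Let $X$ be the curve of $H\mathcal U'$. It maps to the $\xi_{n'}$-line, so the cusps $u\cdot\sigma$ lie above a reduced divisor $B\subset X$ of degree at least $5$.

For large $i$ we have $H\mathcal U'=D_i\mathcal U'$, and $D_i$ is a decomposition group over a point $x_i\in X(k)$. By (DG), for large $i$ the point $x_i$ meets $B$ with multiplicity prime to $\ell$ at some prime outside $S$. Apply (SI) to the divisor of all points of $X$ above $P$. Since $G$ is pro-$\ell$, the group $D_i$ contains a full inertia group of $\Omega/k(X)$ above a point of $B$. So it contains a $D_i\mathcal U'$-conjugate of some $usu^{-1}$, and hence a $\mathcal U$-conjugate of $s$.

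### Step 3. If $\eta$ is good, there is $m$ such that $R'_{\eta_m}\le D_i$ for all large $i$.

Call a vertex $w$ *full* if $H|_w$ is open in $G$. By Proposition 4.2 and $H\Gamma=G$, all deep vertices on a good end are full. For full $w$, isolation gives $D_i|_w=H|_w$ for large $i$.

For full $w$ we also have
$$J_w=H\cap E_w.\tag{7.1}$$
Indeed, put $Q=H|_w$. For large $i$, $(D_i\cap G_w)/(D_i\cap E_w)\cong Q$. So every finite quotient of $(H\cap G_w)/J_w$ is a quotient of $Q$. Since $Q$ is finitely generated, compactness gives a surjection $Q\to(H\cap G_w)/J_w$. Composing with $\theta_w$ gives a surjective endomorphism of $Q$. Finitely generated profinite groups are Hopfian, and (7.1) follows.

Next we claim that every end $\zeta\ne\eta$ has a vertex $w$, not on $\eta$, such that $J_w|_{\eta_n}$ is open in $\Gamma$ for large $n$.

- If $\zeta$ is good, take $w$ full. By (7.1), $J_w\supset R'_{\eta_n}$ for large $n$.
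- If $\zeta$ is bad, Corollary 3.2(a) and Step 2 give $w$ such that $J_w$ moves $\eta$. The group $J_w$ is normalized by $H$, which contains $R'_{\eta_n}$. By (2.1), $J_w\supset R''_{\eta_n}$ for large $n$.

In both cases Proposition 4.2 proves the claim.

Fix a full vertex $u$ on $\eta$, other than the root. Cover $\partial T\setminus\partial_u$ by sets $\partial_{w_1},\dots,\partial_{w_r}$ given by the claim, and fix a large $n$. The groups $D_i\cap E_{w_j}\cap\mathrm{St}(n)$ normalize one another, and their intersection lies in $R_u$. By isolation, their restrictions at $\eta_n$ contain a fixed open normal $U\le\Gamma$ for all large $i$. Taking iterated commutators,
$$(D_i\cap R_u)|_{\eta_n}\supset\gamma_r(U)\ne1 .$$
A nontrivial normal subgroup moves every end. So $D_i\cap R_u$ moves $\eta_m$ for some $m$ independent of $i$.

Since $E_u$ commutes with $R_u$, the group $D_i\cap R_u$ is normalized by the fixed open group $\theta_u^{-1}(H|_u)$. After increasing $m$, this open group contains $R_{\eta_m}$. Now apply (2.1).

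### Step 4. There is a bad end.

Suppose all ends are good. By Step 3 and compactness, $D_i\supset K^{(n)}$ for a fixed $n$ and all large $i$. Since $D_i\cap\Gamma$ has infinite index, its Lie algebra is a proper subalgebra of the nilpotent algebra $\mathfrak g_n$. So some nonzero $\phi_i\in\mathcal F:=(\mathfrak g_n^{\rm ab})^*$ vanishes on $D_i\cap\Gamma$.

By Lemma 5.1(b), there are a curve $Y$ in the tower and functions $g_1,\dots,g_r$ on $Y$, multiplicatively independent modulo constants, whose Kummer characters span a space containing $\mathcal F$. Their zeros and poles lie above $P$. Let $Y^\circ$ be the part of $Y$ not above $P$, and let $F$ be a number field of definition. Let $y_i\in Y(\bar k)$ lie under the place defining $D_i$.

Let $\mathcal H$ be the space of germs of continuous homomorphisms $\mathrm{Gal}(\bar k/k(\mu_{\ell^\infty}))\to\mathbb Q_\ell$. Kummer theory gives an injection
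$$\bar k^\times\otimes\mathbb Q_\ell\hookrightarrow\mathcal H,\qquad z\mapsto[z].$$
Indeed, $L^\times\otimes\mathbb Q_\ell$ injects into $H^1(L,\mathbb Q_\ell(1))$ for each number field $L$, and $H^1(\mathrm{Gal}(L(\mu_{\ell^\infty})/L),\mathbb Q_\ell(1))=0$.

Because $k_\infty\subset k(\mu_{\ell^\infty})$, each $\phi\in\mathcal F$ defines a character of $\pi_1(Y^\circ_{F(\mu_{\ell^\infty})})$. It agrees with the corresponding combination of Kummer characters on the geometric fundamental group. So the two differ by a constant class $\beta(\phi)\in\mathcal H$, linear in $\phi$. Specializing $\phi_i$ at $y_i$ gives
$$\sum_jc_{ij}[g_j(y_i)]=\beta(\phi_i),$$
where $0\ne(c_{ij})_j\in\mathbb Q_\ell^r$ are the coordinates of $\phi_i$.

In particular, $\beta$ maps the span of the $\phi_i$ into $\bar k^\times\otimes\mathbb Q_\ell$. Extending this linear map to $\mathbb Q_\ell^r$, we find fixed $\beta_1,\dots,\beta_r\in\bar k^\times\otimes\mathbb Q_\ell$ with
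$$\sum_jc_{ij}[g_j(y_i)]=\sum_jc_{ij}\beta_j.\tag{7.2}$$
Choose a field embedding $\mathbb Q_\ell\hookrightarrow\mathbb C$ and read (7.2) in $\bar k^\times\otimes\mathbb C$.

The logarithmic Weil height $h$ extends to a seminorm on $\bar k^\times\otimes\mathbb R$. On $\bar k^\times\otimes\mathbb C$, use the sum of the heights of the real and imaginary parts. By Northcott's theorem, $h(a_i)\to\infty$. By the quasi-equivalence of heights on a curve, for each $m\in\mathbb Z^r$,
$$\frac{h\big(\prod_jg_j(y_i)^{m_j}\big)}{h(a_i)}\longrightarrow\frac{\big\|\sum_jm_j\operatorname{div}g_j\big\|_1}{2\deg(t:Y\to\mathbb P^1)} .$$
The right side is a norm on $\mathbb R^r$. Seminorms that converge on $\mathbb Z^r$ converge uniformly on the unit sphere. So for some $\varepsilon>0$ and large $i$, the left side of (7.2) has height at least $\varepsilon\,h(a_i)\max_j|c_{ij}|$. The right side has height $O(\max_j|c_{ij}|)$. This is a contradiction.

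### Step 5. There is no bad end.

Suppose $\xi$ is bad, and put $v=\xi_1$. For large $i$, $D_i$ fixes $v$. So $a_i=f(b_i)$ with $b_i\in\mathbb P^1(k)$, and $D_i|_v=D_{b_i}$. Since $a_i\notin f(\mathcal E)$, this group is open in $G$. Put $\Delta_i=D_i\cap\Gamma$. Then $\Delta_i$ has infinite index in $\Gamma$, but $\Delta_i|_v$ is open in $\Gamma$.

By Step 3 and compactness, for each $n\ge1$ there is $m(n)\ge n$ such that, for large $i$,
$$N_n:=\prod_{u\in T_{m(n)},\ \partial_u\not\subset\partial_{\xi_n}}K_u\ \le\ \Delta_i .$$

We claim that $\Delta_i$ contains some $K^{(n')}$, where $n'$ may depend on $i$. By Theorem C(1), choose $c$ and an open $U\le\mathrm{St}(m(1))$ with $\gamma_c(U)\le K^{(m(1))}$. Since $K^{(m(1))}\le R_vN_1$ and $N_1\le\Delta_i$, we get
$$(\Delta_i\cap R_v)|_v\supset\gamma_c\big((\Delta_i\cap U)|_v\big).$$
The right side contains a nontrivial normal subgroup of $\Gamma$. So $\Delta_i$ contains $K_u$ for all deep $u$ below $v$. Together with $N_1\le\Delta_i$, this proves the claim.

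As in Step 4, some nonzero $\phi_i\in\mathcal A$ therefore vanishes on $\Delta_i$. Since $\Delta_i|_v$ is open, $\phi_i\notin\mathcal A_v$. We check the hypotheses of Lemma 5.2 for a given $n$.

(i) The quotient $E_{\xi_n}/N_n$ virtually embeds in a finite power of $\Gamma/K$, so it is analytic. Hence the virtual characters vanishing on $N_n$ form a space $\mathcal A_{\xi_n}+\mathcal F_n$ with $\mathcal F_n$ finite-dimensional. This space contains $\phi_i$ for large $i$.

(ii) By §6, an open normal subgroup $\mathcal U\le G$ acts on $\mathcal F_n$ by scalars. We may assume it fixes $T_n$ pointwise. Let $s\in E_{\xi_n}$ be an inertia element. By Step 2, for large $i$ the character $\phi_i$ vanishes on a $\mathcal U$-conjugate of $s$, and therefore on $s$. Finitely many such $s$ span the same space of linear forms on $\mathcal F_n$ as all of them do. So for large $i$, $\phi_i$ vanishes on all of them.

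Lemma 5.2 now gives $\phi_i\in\mathcal A_v$ for large $i$, a contradiction.

Steps 4 and 5 are incompatible. So $\mathcal E\setminus f(\mathcal E)$ is finite, and Theorem A follows. ∎
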